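\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\tv}{{\tilde v}}
\newcommand{\vt}{\vartheta}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ee}{\mathsf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Localized energy on rapidly rotating Myers-Perry space-times]
{Localized energy estimates for wave equations on rapidly rotating Myers-Perry space-times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a uniform energy bound and a localized energy estimate for the wave equation on every subextremal $(1+4)$-dimensional Myers-Perry space-time. This removes the smallness assumption of Laul, Metcalfe, Tikare and Tohaneanu, and the range is sharp. The energy bound loses no derivatives, and the degeneracy at the trapped set is only logarithmic. The same estimate holds in every higher dimension if no rotation parameter exceeds the horizon radius. In every odd space-time dimension it holds for all subextremal parameters once finitely many azimuthal modes are removed.
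\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the wave equation on Myers-Perry black holes \cite{MP} whose rotation is not small. Laul, Metcalfe, Tikare and Tohaneanu \cite{LMTT} proved a uniform energy bound and a localized energy estimate in $1+4$ dimensions when both angular momenta are sufficiently small. We remove this restriction, reduce the loss caused by trapping, and treat higher dimensions.

The model for such results is the estimate on Minkowski space $\R^{1+n}$, $n\ge4$. With $A_j=\{2^{j-1}\le r\le 2^j\}$ and space-time $L^2$ norms, let
\[
\|u\|_{LE_M}=\sup_j2^{-j/2}\|u\|_{L^2(A_j)},\qquad
\|f\|_{LE_M^*}=\sum_j2^{j/2}\|f\|_{L^2(A_j)},
\]
and $\|u\|_{LE^1_M}=\|\partial u\|_{LE_M}+\|r^{-3/2}u\|_{L^2}$. Then
\begin{equation}\label{mink}
\|\partial u\|_{L^\infty L^2}+\|u\|_{LE_M^1}\lesssim\|\partial u(0)\|_{L^2}+\|\Box u\|_{LE_M^*+L^1L^2}.
\end{equation}
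This goes back to Morawetz \cite{Mor}. By \cite{MS,MT} it remains true if the metric is perturbed by a tensor $h$ with $|\partial^\alpha h|\le c\la r\ra^{-1-|\alpha|}$ for $|\alpha|\le2$ and $c$ small.

On a black hole, trapped null geodesics force a loss \cite{Sb}. On Schwarzschild the loss can be made logarithmic \cite{MMTT}. Slowly rotating Kerr space-times were treated in \cite{AB,DR2,TT}, and with a logarithmic loss in \cite{To}. The full subextremal Kerr range is due to Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS}; see \cite{HK} for a recent proof in physical space. The argument of \cite{DRS} combines mode stability on the real axis \cite{Wh,SR}, the fact that superradiant frequencies are not trapped, and continuity in the rotation parameter for each azimuthal mode. We follow this plan.

In higher dimensions, the static case was settled in \cite{LM,Sc}. For subextremal $(1+4)$-dimensional Myers-Perry black holes, growing modes were excluded by Cveti\v c, Pope, Whiting and Zhang \cite{CPWZ}, and real modes by Giorgi and Grassi \cite{GG}. Peters \cite{Pe} proved that the trapping is normally hyperbolic. Assuming real mode stability, he deduced Price's law for smooth, compactly supported data. To our knowledge, a bound for the energy and the localized energy in terms of the initial energy alone was available only in the slowly rotating range of \cite{LMTT}.

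Our main result, Theorem \ref{main}, gives such a bound on a subextremal $(1+n)$-dimensional Myers-Perry space-time with rotation parameters $a_i$ and horizon radius $r_+$ in the following cases.
\begin{itemize}
\item[(a)] $n=4$, with no further assumption.
\item[(b)] $n\ge5$ and $\max|a_i|\le r_+$.
\item[(c)] $n\ge 6$ is even, and finitely many azimuthal modes of the solution vanish.
\end{itemize}
The estimate fails on extremal black holes, so (a) is optimal. Where the weights of \cite{LMTT} vanish linearly, ours vanish logarithmically, and at most half a power of the logarithm of the frequency is lost. Some restriction in (b) is to be expected, because for $n=5$ and large rotation there are stably trapped null geodesics \cite{Ig}. We do not determine the best range in (b), nor whether the exceptional modes in (c) can be included.

The main new tool is a representation of the separated radial potential by a $2\times2$ matrix of rational functions with nonnegative residues. It is exact at all frequencies. It determines the structure of the trapping, and in case (b) it yields mode stability without an integral transform. For the latter we compare the signs of $\re(\bar RR')$ on the two sides of the potential barrier, as Hintz \cite{Hi} does on Kerr-de Sitter. Here the signs come from a convexity criterion in the spirit of Hartman \cite{Ha}.

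Section \ref{metric} describes the metric and the trapping. Section \ref{radial} treats the radial equation. In Section \ref{spaces} we define the norms and state the theorem, which is proved in Section \ref{proof}.

\section{The metric}\label{metric}

Let $n\ge4$, $N=\lfloor n/2\rfloor$, $\mu>0$ and $a\in\R^N$. For $\vt\in\Sp$ let $\Omega_{jk}=\vt_j\partial_k-\vt_k\partial_j$ and $\partial_{\phi_i}=\Omega_{2i-1,2i}$. Let $A$ be the skew matrix with $A\vt=\sum a_i\partial_{\phi_i}$, and let $B=-A^2=\operatorname{diag}(b_1,\dots,b_n)$. Put
\[
x=r^2,\quad c_j=\frac1{x+b_j},\quad M=\frac{\det(x+B)^{1/2}}x,\quad F=x\sum c_j\vt_j^2,\quad U=MF.
\]
The Myers-Perry metric is
\[
g=-dt^2+\frac\mu U\bigl(dt-\la A\vt,d\vt\ra\bigr)^2+\frac U{M-\mu}\,dr^2+\la(x+B)d\vt,d\vt\ra .
\]
For $n=4$ it is the metric of \cite{LMTT}, with $\mu=r_s^2$, $U=\rho^2$ and the signs of the rotation parameters reversed.

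A dot denotes $x\partial_x$. The function $\nu=\dot M/M=\frac12\sum xc_j-1$ is nondecreasing. The metric is \emph{subextremal} if $M=\mu$ and $\nu>0$ at some $r=r_+>0$. For $n=4$ this means $|a_1|+|a_2|<\sqrt\mu$. We scale so that $r_+=1$, and then $\mu=M(1)$ is determined by $a$. Unless stated otherwise we assume that
\begin{equation}\label{range}
g\text{ is subextremal, and either $n$ is even or }\max|a_i|\le1 .
\end{equation}
This condition, and each of the cases (a)--(c), persists along the path $sa$, $0\le s\le1$. All constants below are uniform on this path; in the compactness arguments the parameters are allowed to vary on it.

The vector field $T=\partial_t+\sum a_i(x+a_i^2)^{-1}\partial_{\phi_i}$ is timelike for $r>1$, since $g(T,T)=-F(1-\mu/M)$. On a level set of $r$, the metric is a rank one perturbation of $-dt^2+\la(x+B)d\vt,d\vt\ra$, for which $-T$ is dual to $dt-\la A\vt,d\vt\ra$. Inverting it, we find the volume form $rU\,dt\,dr\,d\vt$ and
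\begin{equation}\label{box}
x(M-\mu)U\,\Box_g=\partial_y^2+W,\qquad W=\mu Mx\,\E^2+M(M-\mu)x^2\Phi,
\end{equation}
where
\[
\partial_y=r(M-\mu)\partial_r,\qquad \E=iT,\qquad
\Phi=-\sum_jc_j\vt_j^2\,\partial_t^2+\sum_{j<k}c_jc_k\Omega_{jk}^2 .
\]

To cross the horizon, fix a small $\delta>0$ and a cutoff $0\le\tilde\chi\le1$ which equals $1$ for $r\le1+\delta/2$ and $0$ for $r\ge1+\delta$. Define
\[
d\tv=dt+\frac{\tilde\chi\mu\,dr}{M-\mu},\qquad
d\tilde\phi_i=d\phi_i+\frac{a_i}{x+a_i^2}\,\frac{\tilde\chi\mu\,dr}{M-\mu},
\]
with $(\tv,\tilde\phi)=(t,\phi)$ for $r\ge1+\delta$. In these coordinates $g$ is smooth on $r\ge r_e:=1-\delta$, and $Ug^{-1}(d\tv,d\tv)\le-U-\mu$. Thus the level sets of $\tv$ are spacelike, and so is $\{r=r_e\}$.

\subsection*{Separation of variables}
The equation is separable in all dimensions \cite{FKK}. In our notation this says that the operators $\Phi(x)$ commute with each other. Indeed, if the $b_j$ are replaced by distinct numbers, the residues of $\Phi$ are
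\[
-\vt_j^2\partial_t^2+\sum_{k\ne j}\frac{\Omega_{jk}^2}{b_k-b_j},
\]
the integrals of the Neumann problem \cite{Mos}. They commute because $\Omega_{jk}$ commutes with $\vt_j^2+\vt_k^2$ and with $\Omega_{jl}^2+\Omega_{kl}^2$. The general case follows by continuity. Expanding $\Phi$ at $x=\infty$ shows that the commuting family may be taken to contain $\partial_t$, the $\partial_{\phi_i}$, and the elliptic operator
\[
\Lambda^2=1-\Delta_{\Sp}-(1+|A\vt|^2)\partial_t^2 .
\]
So for each $\omega\in\R$ there is an orthonormal basis of $L^2(\Sp)$ whose elements $S$ give joint eigenfunctions $e^{-i\omega t}S$. We write $\partial_{\phi_i}S=im_iS$ and call $m\in\Z^N$ the azimuthal number. Eigenvalues are denoted by the same letters as the operators. Note that $|\omega|,|m|\le\Lambda$.

Consider now $\vt\in\Sp$, $\omega\in\R$, a vector $\eta\perp\vt$, and a symmetric operator $\Xi\ge0$ on $\vt^\perp$ which annihilates the vectors $\partial_{\phi_i}$. Set
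\begin{equation}\label{datum}
\begin{gathered}
m_i=\la\eta,\partial_{\phi_i}\ra,\qquad \E=\omega-\sum\frac{a_im_i}{x+a_i^2},\\
\Phi=\omega^2\sum c_j\vt_j^2-\sum_{j<k}c_jc_k\bigl(\la\eta,\Omega_{jk}\ra^2+\la\Xi\Omega_{jk},\Omega_{jk}\ra\bigr),\\
\Lambda^2=1+\omega^2(1+|A\vt|^2)+|\eta|^2+\tr\Xi .
\end{gathered}
\end{equation}
If $(\omega,\eta,\Xi)\neq0$, we call the function $W$ given by \eqref{box} an \emph{admissible potential}. For $\Xi=0$ it is the principal symbol of the operator $W$.

\begin{lemma}\label{maxpt}
The eigenvalues of every joint eigenfunction have the form \eqref{datum}. Hence every sequence of eigenfunctions with $\Lambda\to\infty$ has a subsequence along which $W/\Lambda^2$ converges to an admissible potential, smoothly on compact subsets of $x>0$.
\end{lemma}

\begin{proof}
Let $\vt$ be a maximum point of $|S|$. At this point take $\eta=\nabla\arg S$ and $\Xi=-\nabla^2\log|S|$. Then $\Xi\ge0$, and $\Xi\partial_{\phi_i}=0$ because $\partial_{\phi_i}|S|\equiv0$. Now \eqref{datum} follows from
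\[
\re(\Omega_{jk}^2S/S)(\vt)=-\la\eta,\Omega_{jk}\ra^2-\la\Xi\Omega_{jk},\Omega_{jk}\ra .
\]
For the second assertion, pass to a limit of $(\vt,\omega/\Lambda,\eta/\Lambda,\Xi/\Lambda^2)$.
\end{proof}

For later use we record the expansion at infinity
\begin{equation}\label{far}
\frac W{x(M-\mu)^2}=\omega^2-\frac{\Lambda^2}{r^2}+O\Bigl(\frac{1+\omega^2}{r^2}+\frac{\Lambda^2}{r^4}\Bigr),
\end{equation}
which may be differentiated.

\subsection*{The structure of admissible potentials}
Fix $(\vt,\omega,\eta,\Xi)$. Let $e=A\vt$ and $\zeta=\omega e-\eta$. Let $A'$ and $B'$ be the compressions of $A$ and $B$ to $\vt^\perp$, and let $C=-A'^2$, so that $B'=C+e\otimes e$. With $N'=\lfloor(n-1)/2\rfloor$, the eigenvalues of $C$ are numbers $0\le t_1\le\dots\le t_{N'}\le\max a_i^2$, each repeated twice, and one further $0$ if $n$ is even. With $\mathsf R=(x+C)^{-1}$, define
\[
p=1+\la\mathsf Re,e\ra,\qquad k=\omega+\la\mathsf Re,\zeta\ra,\qquad q=\la\mathsf R\zeta,\zeta\ra+\tr(\mathsf R\Xi).
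\]

\begin{lemma}\label{rep}
We have
\[
F=\frac1p,\qquad U=x^{n/2-1}\prod_\alpha\Bigl(1+\frac{t_\alpha}x\Bigr),\qquad \E=\frac kp,\qquad \Gamma:=\E^2-x\Phi=\frac qp .
\]
\end{lemma}

\begin{proof}
Taking a Schur complement gives $xM=\det(r+A)=rp\det(r+A')$. Cramer's rule gives $F/x=\det(x+B')/\det(x+B)$, and $\det(x+B')=p\det(r+A')^2$. This proves the first two formulas. Next,
\[
(x+B')^{-1}=\mathsf R-\frac{\mathsf Re\otimes\mathsf Re}p,\qquad
\sum\frac{a_i}{x+a_i^2}\partial_{\phi_i}=(x+B')^{-1}e=\frac{\mathsf Re}p .
\]
In particular $\Xi\mathsf Re=0$. Lagrange's identity turns \eqref{datum} into
\begin{equation}\label{Phi}
x\Phi=F\bigl(\omega^2-\tr[(x+B')^{-1}(\eta\otimes\eta+\Xi)]\bigr).
\end{equation}
The last two formulas follow by substitution.
\end{proof}

If $q\equiv0$, then $k=\omega\ne0$ and $W=\omega^2xU^2>0$. Otherwise $q>0$ for $x>0$, and
\begin{equation}\label{factor}
W=G\,(\mu-V),\qquad G=xUq,\quad V=U\sigma,\quad \sigma=p-\frac{k^2}q=-\frac{p^2x\Phi}q .
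\end{equation}
For $x>0$ we have $V\le M$, with equality exactly where $\E=0$.

For $\im x>0$ the matrix $\mathbf m=\left(\begin{smallmatrix}p&k\\k&q\end{smallmatrix}\right)$ has nonpositive imaginary part. The same is then true of $q$, and of $\sigma=z^*\mathbf mz$ with $z=(1,-k/q)$. A nonzero real rational function $\varphi$ with this property is nonincreasing between its poles, and its zeros and poles are real, simple and interlaced. Therefore
\begin{equation}\label{phase}
\frac{\varphi'(x)}{\varphi(x)}=-\int_{\{\varphi<0\}}\frac{ds}{(x-s)^2}\qquad\text{wherever }0<\varphi(x)<\infty .
\end{equation}
The function $\sigma$ has no poles in $x>0$. At $+\infty$ it tends to $-\infty$ if $\omega\ne0$, and to $1$ if $\omega=0$. Suppose that $\sigma(1)>0$. If $\omega\ne0$, then $\sigma$ has a unique zero $x_0>1$ and we set $L=x_0-x$. If $\omega=0$ we set $L=1$. In both cases we write
\begin{equation}\label{GHv}
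H=V/L,\qquad v=\mu/H-L,\qquad W=GHv .
\end{equation}

\begin{lemma}\label{class}
Let $n\ge5$, $\max|a_i|\le1$ and $\sigma(1)>0$. Let $\lambda$ be one of $\nu$, $\lambda_G=\dot G/G$ and $\lambda_H=\dot H/H$. Then for $x\ge1$, with $\theta=1/(x+1)$,
\[
\lambda\ge\max\Bigl(\frac32-2\theta,\frac{N'-1}2\Bigr),\qquad 0\le\dot\lambda\le\theta(\lambda+1),\qquad \ddot\lambda\ge-\dot\lambda,\qquad \dot\lambda_G\le\frac{N'}4 .
\]
Moreover $\partial_x^2v>0$ for $x>1$, and $\partial_x^3v\le0$ for $x\ge2$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{count}
\lambda=\frac n2-1-\int_0^1\frac{x\,\mathfrak c(t)}{(x+t)^2}\,dt,\qquad 0\le\mathfrak c\le N .
\end{equation}
For $\nu$ we have $\mathfrak c=\#\{a_i^2>t\}$. For $\lambda_G$, \eqref{phase} gives $\mathfrak c=\#\{t_\alpha>t\}-1_{q(-t)>0}$. This lies in $[0,N']$, because $q(-t)<0$ for $t>t_{N'}$.

For $\lambda_H$, \eqref{phase} gives $\mathfrak c=\#\{t_\alpha>t\}+1_{\sigma(-t)<0}$. This vanishes for $t>1$, since $\Phi\le0$ and $q<0$, and hence $\sigma\ge0$, on $x<-1$. If $n$ is even, then $\mathfrak c\le N'+1=N$. If $n$ is odd, then $\sigma$ has no pole on $(-t_1,1]$ and so is positive there, which again gives $\mathfrak c\le N$.

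By \eqref{count}, $\lambda\ge n/2-1-N\theta$. This implies the stated lower bounds and $\lambda+1\ge N(1-\theta)$. The other bounds follow from
\[
\dot\lambda=\int_0^1\mathfrak c\,\frac{x(x-t)}{(x+t)^3}\,dt\le\theta(1-\theta)\max\mathfrak c,\qquad
\ddot\lambda+\dot\lambda=\int_0^1\mathfrak c\,\frac{2xt(2x-t)}{(x+t)^4}\,dt .
\]

Now let $\lambda=\lambda_H$. Then $\partial_x^2v=\mu x^{-2}H^{-1}Q$, where
\[
Q=\lambda^2+\lambda-\dot\lambda\ge(\lambda+1)(\lambda-\theta)>0\qquad(x>1).
\]
For $x\ge2$ we have $\theta\le1/3$ and $\lambda\ge5/6$, so
\[
\dot Q\le2(\lambda+1)\dot\lambda\le\tfrac23(\lambda+1)^2\le(\lambda+2)(\lambda+1)(\lambda-\tfrac13)\le(\lambda+2)Q .
\]
This says that $\partial_x^3v\le0$.
\end{proof}

\begin{proposition}\label{zeros}
Let $W$ be admissible and put $\kappa=\mu\E(1)$. Then $W$ has at most two zeros in $[1,\infty)$, counted with multiplicity, and one of the following holds on this half-line.
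\begin{itemize}
\item[(i)] $W\ge0$ and $\omega\kappa>0$. There is at most one zero, and it is a nondegenerate minimum.
\item[(ii)] $\{W<0\}$ is a nonempty interval, and all zeros are simple.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume $q\not\equiv0$. By \eqref{box} and \eqref{factor}, $W(1)=\kappa^2$, and $\partial_xW(1)<0$ if $\kappa=0$. Near infinity, $W>0$ if $\omega\ne0$ and $W<0$ if $\omega=0$. If $\omega\kappa<0$, then $\E$ has a zero in $x>1$, and $W<0$ there. So it suffices to count the zeros. There are none if $\sigma(1)\le0$; assume that $\sigma(1)>0$. If $n$ is odd, the count follows from the convexity of $v$.

Let $n$ be even, so that $U=\prod(x+t_\alpha)$. Let $J$ be the component of $\{x>-t_1:\ 0<\sigma<\infty\}$ which contains $1$. By \eqref{phase}, on $J$ we have
\[
\frac{V'}V=\int_{\R\setminus J}\frac{\mathfrak n(s)\,ds}{(x-s)^2},\qquad \mathfrak n(s)=\#\{\alpha:s<-t_\alpha\}-1_{\sigma(s)<0}.
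\]
Here $\mathfrak n\ge0$ for $s<-t_1$, $\mathfrak n\le0$ for $s>-t_1$, and $\mathfrak n\not\equiv0$.

We use Laguerre's rule \cite[Part V]{PS}: a Laplace transform has no more real zeros, counted with multiplicity, than its density has sign changes. Since $(x-s)^{-2}=\int_0^\infty\tau e^{-\tau x}e^{\tau s}d\tau$, two applications give the same rule for the kernel $(x-s)^{-2}$, $s<x$.

If $\omega=0$, then $J$ is unbounded, so $V'$ has at most one zero and $V-\mu$ at most two. If $\omega\neq0$, first apply the map $s\mapsto(x_0-s)^{-1}$ to both variables. It preserves the kernel up to a positive factor, and the new density has at most two sign changes. Hence $V-\mu$ has at most three zeros in $J$. But $V\le M<\mu$ immediately to the left of $1$, and $V(x_0)=0$. The number of zeros in $[1,x_0)$ is therefore even, and there are none beyond $x_0$.
\end{proof}

Null geodesics satisfy $(\text{momentum dual to }y)^2=W$, with $\Xi=0$. Thus the trapped ones have constant $r$, located at a double zero of $W$. We call these values of $r$ the \emph{trapped radii}. By \eqref{far} and the behavior of $W$ at $x=1$, they form a compact subset of $(1,\infty)$.

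\section{The radial equation}\label{radial}

Fix a joint eigenfunction with $\omega\in\R$. In this section a prime denotes $\partial_y$. We study
\begin{equation}\label{ode}
R''+WR=f,
\end{equation}
with $f$ compactly supported in $r>1$. A solution is \emph{outgoing} if $e^{i\kappa y}R$ is a smooth function of $r$ up to $r=1$ and, as $r\to\infty$,
\[
R=c\,r^{(1-n)/2}e^{i\omega r}(1+O(r^{-1}))\quad(\omega\ne0),\qquad R=O(r^{2-n})\quad(\omega=0).
\]
These asymptotics may be differentiated. We write $\bar RR'=Y+iJ$.

\begin{proposition}\label{high}
Let $I\subset(1,\infty)$ be a compact interval. There is a $\Lambda_0$ such that outgoing solutions with $\Lambda\ge\Lambda_0$ and $f$ supported in $I$ satisfy
\[
\sup_I\,(|W|+\Lambda)^{1/4}|R|\lesssim\int(|W|+\Lambda)^{-1/4}|f|\,dy .
\]
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\Lambda\to\infty$, for which the normalized data of Lemma \ref{maxpt} converge and $W/\Lambda^2\to W_0$. Enlarge $I$ so that its endpoints are close to $1$ and $\infty$, and the zeros of $W_0$ in $r>1$ are interior. Put
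\[
D=|W'|^{2/3}+\Lambda,\qquad K=(|W|+D)^{1/2},\qquad \ee^2=K|R|^2+K^{-1}|R'|^2 .
\]
We may assume that $\max_I\ee=1$ and $\int K^{-1/2}|f|\to0$. Then $J$ varies by $o(1)$ on $I$.

\emph{Step 1: it suffices to show that $\ee\to0$ at both endpoints of $I$.} Split $I$ into the sets $W\ge D$, $|W|\le D$ and $W\le-D$. Since $W$ and $dr/dy$ are rational functions of $r$ of bounded degree, these sets have boundedly many components.

Where $W\ge D$, let $h=W^{-1/2}$. Then $|h'|\le1/2$, and $h'$ has boundedly many intervals of monotonicity, so $\int|h''|\lesssim1$. The quantity $h|R'|^2+h^{-1}|R|^2-h'Y$ is comparable to $\ee^2$. Its derivative is $-h''Y+O(K^{-1/2}|f|)$.

On a component of $|W|\le D$, the function $K$ is comparable to a constant, and the length is $O(1/K)$. This is clear near a simple zero of $W_0$, where $K\approx\Lambda^{2/3}$. Near a double zero we have $W''\approx\Lambda^2$, so $K^2\approx(\Lambda^2s)^{2/3}+\Lambda$, where $s$ is the distance to the minimum point of $W$. If $s$ ranges over $[s_1,s_2]$ on the component, then $\Lambda^2(s_2^2-s_1^2)\lesssim(\Lambda^2s_2)^{2/3}+\Lambda$. This gives the assertion both for $s_2\lesssim\Lambda^{-1/2}$ and for $s_2\gg\Lambda^{-1/2}$.

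By Gronwall's inequality, the property $\ee=o(1)$ propagates across the components of these two sets.

The set $W\le-D$ is empty or a single interval $[y_1,y_2]$. This follows from Proposition \ref{zeros}, because $W+D$ is monotone near a simple zero of $W_0$, and decreases and then increases near a double zero. On $[y_1,y_2]$ let $b=|W|^{1/2}$ and $R_\pm=b^{-1/2}(R'\pm bR)$. Then
\begin{equation}\label{dich}
R_\pm'=\pm bR_\pm-\frac{b'}{2b}R_\mp+b^{-1/2}f,\qquad \Bigl|\frac{b'}{2b}\Bigr|\le\frac b4 .
\end{equation}
Integrating $R_+$ from the right and $R_-$ from the left gives $\sup_{[y_1,y_2]}\ee\lesssim\ee(y_1)+\ee(y_2)+o(1)$. So smallness at both endpoints of $I$ would contradict $\max\ee=1$.

\emph{Step 2: $J\to0$.} In case (i) for $W_0$, the outgoing conditions give $\omega J\ge0$ at the right endpoint and $\kappa J\le0$ at the left one. Since $\omega\kappa>0$, we get $J\to0$. In case (ii), take any fixed closed subinterval of $I$ on which $W_0<0$. There $b\approx\Lambda$ and $b'/b=O(1)$. By \eqref{dich}, $R_+\to0$ at each point except its right endpoint, and $R_-\to0$ at each point except its left endpoint. Again $J\to0$.

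\emph{Step 3: the endpoints.} To the left of $I$ use $s=-y$, $z=R$ and $k_\infty=\kappa$. To the right use $s=r$, $z=(r(M-\mu))^{1/2}R$ and $k_\infty=\omega$. In both cases $z_{ss}+\tilde Wz=0$ on a half-line $s\ge s_0$, and $\tilde W\to k_\infty^2$. On the left $\tilde W=W$, and on the right $\tilde W$ has the expansion \eqref{far}. Moreover
\begin{equation}\label{end}
\partial_s\bigl(|z_s|^2+\tilde W|z|^2\bigr)=\tilde W_s|z|^2,\qquad \lim_{s\to\infty}\bigl(|z_s|^2+\tilde W|z|^2\bigr)=2|k_\infty J| .
\end{equation}
If $k_\infty/\Lambda$ has a nonzero limit, then $\tilde W\approx\Lambda^2$ and $\int|\tilde W_s|\lesssim\Lambda^2$. Hence $\ee^2\lesssim|J|\to0$ at the endpoint.

If $k_\infty/\Lambda\to0$, then $W_0<0$ at the endpoint and $\tilde W_s>0$ on the half-line. The function $|z|$ is convex where $\tilde W<0$. If $k_\infty\ne0$, then $|z_s|^2\le2|k_\infty J|$ at the zero of $\tilde W$, by \eqref{end}. If $k_\infty=0$, then $|z|$ is convex and bounded. In both cases
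\[
\partial_s|z|(s_0)\le|2k_\infty J|^{1/2}=o(\Lambda^{1/2}).
\]
At the right endpoint this gives $|R_+|^2-|R_-|^2=4Y\le o(1)$. As $R_-\to0$ there by Step 2, we obtain $\ee\to0$. The left endpoint is symmetric.
\end{proof}

We turn to mode stability on the real axis. For $n=4$ and nonzero rotation parameters it is proved in \cite{GG}. We include a short proof of that case which also allows them to vanish.

\begin{proposition}\label{modes}
In cases (a) and (b), every outgoing solution of \eqref{ode} with $f=0$ vanishes. In case (c) there is an $m_0$ such that the same holds if $m=0$ or $|m|\ge m_0$.
\end{proposition}

\begin{proof}
The flux $J$ is constant. It equals $\omega|c|^2$ at infinity and $-\kappa|R|^2$ at the horizon. Thus $R=0$ unless $\omega\kappa<0$ or $\omega=\kappa=0$. In the second case $W\le0$ by Proposition \ref{zeros}. Then $Y'=|R'|^2-W|R|^2\ge0$ and $Y\to0$ at both ends, so $R=0$. This settles $m=0$, and Proposition \ref{high} completes case (c).

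After a complex conjugation we may now assume that $\kappa<0<\omega$.

\emph{Case (a).} Here $\Delta:=x(M-\mu)=(x-1)(x-x_-)$ with $0\le x_-<1$, and $\partial_y=2\Delta\partial_x$. The poles in \eqref{box} cancel, and $W$ is a real cubic polynomial in $x$, as in \cite{LMTT}. We have $W(x_-)\ge0$. This is clear from \eqref{box} if $x_->0$, while $W(0)=a_1^2m_2^2$ if, say, $a_2=0$.

Continue $R$ through the upper half $x$-plane. Then $J$ is constant on $(-\infty,x_-)$ and on $(x_-,1)$, with values $J_1$ and $J_2$. The asymptotics at infinity persist for $0\le\arg x\le\pi$ \cite[Chapter 7]{Ol}. So $R$ decays like $e^{-\omega\sqrt{|x|}}$ as $x\to-\infty$, and $J_1=0$. Near $x=1$ we have $R=(x-1)^{i\xi}R_0$ with $\xi>0$ and $R_0$ holomorphic. If $R\ne0$, then $R_0(1)\ne0$ and $J_2>0$.

The exponents at $x_-$ are $\pm i\tau$ with $\tau\ge0$. If $\tau>0$, write $R\sim\alpha(x-x_-)^{i\tau}+\beta(x-x_-)^{-i\tau}$. Up to a common positive factor,
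\[
J_2=|\beta|^2-|\alpha|^2,\qquad J_1=e^{2\pi\tau}|\beta|^2-e^{-2\pi\tau}|\alpha|^2 .
\]
If $\tau=0$, write $R\sim\alpha+\beta\log(x-x_-)$. Then $J_1-J_2$ is a positive multiple of $|\beta|^2$. In both cases $J_1\ge J_2$, a contradiction.

\emph{Case (b).} There is an $x_1>1$ with $\E(x_1)=0$. By Proposition \ref{zeros}, $W$ has exactly two zeros $x_2,x_3$, and $1<x_2<x_1<x_3$. Let $h=W^{-1/2}$. We shall show that
\begin{equation}\label{convex}
\begin{gathered}
\dot W(1)<0,\qquad h'>0\ \text{ on }(1,x_2),\qquad h'<0\ \text{ on }(x_3,\infty),\\
h''\ge0\ \text{ on both intervals.}
\end{gathered}
\end{equation}
Grant this for the moment. The function $P=h|R'-i\sqrt WR|^2$ satisfies $P'=h'Y'$, so
\[
(P/h'-Y)'=-Ph''/h'^2\le0 .
\]
Near the horizon $P=O((x-1)^2)$ and $h'\approx x-1$. Near infinity $P=O(r^{-2})$ and $|h'|\approx r^{-1}$. Also $Y\to0$ at both ends. Hence $Y\ge P/h'\ge0$ on $(1,x_2)$ and $Y\le P/h'\le0$ on $(x_3,\infty)$. Since $Y'=|R'|^2+|W||R|^2$ on $(x_2,x_3)$, it follows that $R=0$.

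We now prove \eqref{convex}, using \eqref{GHv} and Lemma \ref{class}. Since $k(x_1)=0$, we have $k=(x_1-x)\la\mathsf R(x)\mathsf R(x_1)e,\zeta\ra$. The Schwarz inequality and $1-F\le\theta$ give
\begin{equation}\label{super}
1-\frac VM=\frac{\E^2}\Gamma=\frac{k^2}{pq}\le\theta\Bigl(1-\frac x{x_1}\Bigr)^2 .
\end{equation}
At $x=x_0$ this yields $x_0\ge x_1^2+2x_1\ge3x_1$.

\emph{The horizon.} At $x=1$ let $\vt'=(1+B)^{-1/2}\vt$, $\eta'=(1+B)^{-1/2}\eta$ and $\ell=|\vt'\wedge\eta'|$. The numbers $m_i/(1+a_i^2)$ are the $(2i-1,2i)$ components of $\vt'\wedge\eta'$. Replacing $\eta'$ by its part orthogonal to $\vt'$ and using the Schwarz inequality, we see that the sum of their moduli is at most $\ell$. By \eqref{datum},
\[
0<\omega<\ell,\qquad \Gamma\ge\E^2+\ell^2-\omega^2,\qquad \E+\dot\E=\omega-\sum\frac{a_i^3m_i}{(1+a_i^2)^2}\ge\omega-\frac\ell2 .
\]
As $\E<0$, we obtain $4\E(\E+\dot\E)\le2|\E|(\ell-\omega)\le\E^2+(\ell-\omega)^2<\Gamma$. Also $\nu\ge1/2$, and $\Gamma\ge2\E^2$ by \eqref{super}. Therefore
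\[
\mu^{-2}\dot W(1)=\E^2+2\E\dot\E-\nu(\Gamma-2\E^2)\le2\E(\E+\dot\E)-\Gamma/2<0 .
\]

\emph{The interval $(1,x_2)$.} Put $\xi=x/x_1<1$, $\rho=V/(\mu-V)$ and $\alpha=x/(x_0-x)$. Then $\Theta:=-\dot W/W=\rho(\lambda_H-\alpha)-\lambda_G$, and
\[
\dot\Theta\ge\rho\bigl[(1+\rho)(\lambda_H-\alpha)^2-\alpha(1+\alpha)\bigr]-\dot\lambda_G .
\]
By \eqref{super}, $1+\rho\ge2(1-\xi)^{-2}$, and in particular $\rho\ge1+4\xi$. Since $\alpha\le\xi/(3-\xi)$ and $\lambda_H\ge1/2$,
\[
\lambda_H-\alpha\ge\frac{3(1-\xi)}{3-\xi}\lambda_H,\qquad \alpha(1+\alpha)\le\frac{12\xi}{(3-\xi)^2}\lambda_H^2 .
\]
Consequently, as $N'\ge2$,
\[
\dot\Theta\ge\frac{(1+4\xi)(18-12\xi)}{9}\lambda_H^2-\dot\lambda_G\ge\frac{(N'-1)^2}2-\frac{N'}4\ge0 .
\]
Thus $\Theta>0$, and $h'=(M-\mu)\Theta W^{-1/2}$ is a product of positive nondecreasing functions.

\emph{The interval $(x_3,\infty)$.} Integrating $\nu\ge\frac32-2\theta$ gives
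\[
\frac M\mu\ge\frac{(x+1)^2}{4\sqrt x}\ge0.76\,x .
\]
If $x_1<2$, then \eqref{super} shows that $V(2)\ge\frac23M(2)>\mu$. So $x_3>2$ in all cases. Next, $(x-1)\dot\nu\le3\nu\frac{x-1}{x+1}\le0.52\,\nu x$. Hence $2M/\mu-\nu(x-1)$ is nondecreasing, and
\[
\beta:=\frac{\mu\nu}{M-\mu}\le\frac2{x-1}.
\]

Let $s=\lambda_G+\lambda_H$ and $l=\dot v/v$. By \eqref{factor} and \eqref{Phi},
\[
\frac{GH}{M^2}=\frac{x^2\Phi}{x-x_0}=F\tr\bigl[x(x+B')^{-1}(x_0+B')^{-1}(\eta\otimes\eta+\Xi)\bigr].
\]
This is nondecreasing, so $s\ge2\nu\ge1$. Also $\dot s\le\theta(s+2)$. As $v$ is convex and $v(x_3)=0$, we have $l\ge x/(x-2)$. As $v_{xxx}\le0$, the function $v_x^2-2vv_{xx}$ is nondecreasing and hence nonnegative. This means that $\dot l\le l-l^2/2$.

Now $-h'=(M-\mu)(s+l)W^{-1/2}>0$, and
\begin{align*}
-(s+l)\,x\partial_x\log(-h')&=(s+l)\Bigl(\frac{s+l}2-\nu-\beta\Bigr)-\dot s-\dot l\\
&\ge s\Bigl(\frac l2-\beta-\theta\Bigr)+l(l-1-\beta)-2\theta .
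\end{align*}
Write $l=1+z$. Then $x\ge2+2/z$, so $\beta\le2z/(z+2)$ and $\theta\le z/(3z+2)$. The last line, multiplied by $2(z+2)(3z+2)$, is therefore at least
\[
(s-1)(4-3z^2+3z^3)+(2-3z)^2+z(4-12z+13z^2)+6z^4>0 .
\]
So $-h'$ is decreasing. This completes the proof of \eqref{convex}.
\end{proof}

\section{Localized energy spaces}\label{spaces}

We work in $\M_R=\{\tv\ge0,\ r\ge r_e\}$, with lateral boundary $\Sigma_R^+=\M_R\cap\{r=r_e\}$. Let $\partial u=(\partial_\tv u,\partial_ru,r^{-1}\Omega_{jk}u)$ and
\[
E[u](\tv_0)=\int_{\tv=\tv_0}|\partial u|^2r^{n-1}dr\,d\vt,\qquad
E[u](\Sigma_R^+)=\int_{\Sigma_R^+}|\partial u|^2d\tv\,d\vt .
\]
Initial data are taken in the completion, for this energy, of the smooth data with bounded support.

Fix $\epsilon>0$. For each $r>1$, the operators $\Lambda^{-2}W$, $\Lambda^{-2}\partial_rW$ and $\Lambda^{-1}$ on $L^2(\R\times\Sp)$ are bounded, self-adjoint and commuting. Define positive operators $\dd$ and $w$ by
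\[
\dd^2=\Lambda^{-4}\bigl(W^2+(\partial_rW)^2\bigr)+\Lambda^{-2},\qquad
w^2=\la\log\dd\ra^{-1-\epsilon}+\la\log\Lambda\ra^{-1}.
\]
In terms of Sobolev norms on $\R\times\Sp$,
\begin{equation}\label{dnorm}
\|\dd\Lambda^j\varphi\|\approx\|W\varphi\|_{H^{j-2}}+\|(\partial_rW)\varphi\|_{H^{j-2}}+\|\varphi\|_{H^{j-1}},\qquad j=0,1 .
\end{equation}
By elliptic regularity, $\dd\approx1$ and $w\approx1$ on compact sets of radii $r>1$ that are not trapped. At the trapped set $\dd$ vanishes to first order, like the weights of \cite{TT,LMTT}. The weight $w$ dominates every positive power of $\dd$.

Let $\chi\in C_c^\infty((1,\infty))$ equal $1$ near the trapped radii. Set
\begin{align*}
\|u\|_{LE^1_w}&=\|w\chi\,\partial u\|_{L^2}+\|(1-\chi)\partial u\|_{LE_M}+\|\partial_ru\|_{LE_M}+\|r^{-3/2}u\|_{L^2},\\
\|f\|_{LE^*_w}&=\|w^{-1}\chi f\|_{L^2}+\|(1-\chi)f\|_{LE_M^*}.
\end{align*}
Here $\partial u$ and $f$ are extended by zero to negative times. We take $\delta$ so small that $\tv=t$ on the support of $\chi$. Different choices of $\chi$ give equivalent norms.

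\begin{theorem}\label{main}
Let $g$ be a subextremal $(1+n)$-dimensional Myers-Perry metric, and let $\delta>0$ be sufficiently small. Assume that
\begin{itemize}
\item[(a)] $n=4$, or
\item[(b)] $n\ge5$ and $\max|a_i|\le r_+$.
\end{itemize}
Then every solution of $\Box_gu=f$ in $\M_R$ satisfies
\begin{equation}\label{est}
\|u\|_{LE_w^1}^2+\sup_{\tv\ge0}E[u](\tv)+E[u](\Sigma_R^+)\lesssim E[u](0)+\|f\|^2_{LE_w^*+L^1L^2}.
\end{equation}
\begin{itemize}
\item[(c)] If $n\ge6$ is even, then for any subextremal parameters there is an $m_0$ such that \eqref{est} holds for all solutions with no azimuthal components in the range $0<|m|<m_0$.
\end{itemize}
\end{theorem}

Subextremality is necessary, because a degenerate horizon has no red-shift; compare \cite{Sb,AAG}. Indeed, suppose that $M-\mu$ has a double zero at $r=1$. Let $u_\lambda=\lambda^{1/2}\varphi((r-1)/\lambda)$, where $0\ne\varphi\in C_c^\infty((1,2))$. On each time slice, $\|\partial_ru_\lambda\|^2_{L^2}=E[u_\lambda]\approx1$ and $\|\Box_gu_\lambda\|_{L^2}=O(\lambda)$. On a fixed interval $0\le\tv\le\tv_0$, the homogeneous solution $u$ with the same data therefore differs from $u_\lambda$ by $o(1)$ in energy as $\lambda\to0$. Hence $\|\partial_ru\|_{LE_M}^2\gtrsim\tv_0E[u](0)$, with $\tv_0$ arbitrary, even if the norms are restricted to $r\ge1$. For $n=4$ the estimate thus holds exactly when the horizon is nondegenerate.

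\section{Proof of Theorem \ref{main}}\label{proof}

Let $I_j=[1+j\delta,(j\delta)^{-1}]$, with $\delta$ so small that the trapped radii lie in the interior of $I_5$. We also write $I_j$ for the region where $r\in I_j$. Choose a partition of unity $1=\chi_h+\chi_0+\chi_\infty$ in $r$. Here $\chi_0$ is supported in $I_2$ and equals $1$ on $I_3$, while $\chi_h$ and $\chi_\infty$ are supported to the left and to the right of $I_3$.

By orthogonality and Minkowski's inequality, it suffices to treat a single azimuthal number $m$ covered by Proposition \ref{modes}, with a constant in \eqref{est} that is independent of $m$.

\subsection*{The weight}

\begin{lemma}\label{mult}
Let $r\in I_1$, and let $\psi$ be a function on $\R\times\Sp$ which is bounded with all its derivatives. Then
\[
\|w^{\pm1}\psi\varphi\|\lesssim\|w^{\pm1}\varphi\|,\qquad \|w\partial_t\varphi\|+\|w\Omega_{jk}\varphi\|\lesssim\|w\Lambda\varphi\| .
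\]
\end{lemma}

\begin{proof}
The operators $\psi$, $\partial_t\Lambda^{-1}$ and $\Omega_{jk}\Lambda^{-1}$ are bounded for the norms $\|\varphi\|$ and $\|\Lambda^{-1}\varphi\|$. They are also bounded for $\|\dd\varphi\|$, as one sees by commuting $\psi$ and $\Omega_{jk}$ with the differential operators in \eqref{dnorm}. Since
\[
\|\min(1,2^j\dd)\varphi\|^2\approx\inf_{\varphi=\varphi_0+\varphi_1}\bigl(\|\varphi_0\|^2+4^j\|\dd\varphi_1\|^2\bigr),
\]
they are uniformly bounded for these norms, and likewise with $\Lambda^{-1}$ in place of $\dd$. Now use
\[
w^2\approx\sum_{j\ge1}j^{-2-\epsilon}\min(1,2^j\dd)^2+\sum_{j\ge1}j^{-2}\min(1,2^j\Lambda^{-1})^2 .
\]
The bound with $w^{-1}$ follows by duality.
\end{proof}

\begin{lemma}\label{weighted}
Every solution of \eqref{ode} satisfies
\begin{equation}\label{cacc}
\|w^{-1}R'\|_{L^2(I_2)}\lesssim\|w\Lambda R\|_{L^2(I_1)}+\|f\|_{L^2(I_1)} .
\end{equation}
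If $R$ is outgoing, $f$ is supported in $I_1$, and $\Lambda\ge\Lambda_0$ with $\Lambda_0$ large, then
\begin{equation}\label{modeest}
\|w\Lambda R\|_{L^2(I_1)}\lesssim\|w^{-1}f\|_{L^2}.
\end{equation}
There is a $c>0$ such that $w\approx1$ on $I_1$ whenever $|\omega|\le c\Lambda$.
\end{lemma}

\begin{proof}
Let $\gamma=\chi_1(\dd+\Lambda^{-1/2})^{-1/4}$, where $\chi_1$ is supported in $I_1$ and equals $1$ on $I_2$. Pairing \eqref{ode} with $\gamma^2R$ gives
\[
\|\gamma R'\|^2\lesssim\int\bigl(\gamma^2|W|+\gamma'^2+\gamma^4\bigr)|R|^2+\|f\|^2 .
\]
Since $|W|\le\Lambda^2\dd$ and $|\dd'|\lesssim1$, the bracket is $\lesssim\Lambda^2\dd^{1/2}+\Lambda^{5/4}\lesssim w^2\Lambda^2$. As $w^{-1}\lesssim\gamma$ on $I_2$, this proves \eqref{cacc}.

By Proposition \ref{high} and the Schwarz inequality, \eqref{modeest} follows from
\[
\int_{I_1}w^2\bigl(|W|\Lambda^{-2}+\Lambda^{-1}\bigr)^{-1/2}dy\lesssim1 .
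\]
By Lemma \ref{maxpt} and Proposition \ref{zeros}, this needs to be checked only near a double zero of a limiting potential. There $W/\Lambda^2=s^2-b$ in a uniformly smooth coordinate $s$. The region $s^2\le4(|b|+\Lambda^{-1})$ contributes $O(1)$ by scaling. Elsewhere $\dd\approx|s|\ge\Lambda^{-1/2}$, and the integrand is $\lesssim w^2/|s|$, whose integral is bounded.

The last assertion follows from Lemma \ref{maxpt}, since admissible potentials with $\omega=0$ have only simple zeros.
\end{proof}

\subsection*{The horizon and infinity}
We use two model problems. The first is the wave equation on $\R^{1+n}$ for a stationary axisymmetric metric which equals $g$ for $r\ge(5\delta)^{-1}$ and is flat for $r\le(10\delta)^{-1}$. It satisfies \eqref{mink} if $\delta$ is small.

The second is $\Box_g\varphi=f$ on $r_e\le r\le1+5\delta$, with a Dirichlet condition at $r=1+5\delta$. The surface gravity is positive. So by \cite[Theorem 7.1]{DR} and averaging over the rotations, there is a stationary future timelike vector field $Z$ whose deformation tensor, contracted with the energy-momentum tensor of $\varphi$, is $\gtrsim|\partial\varphi|^2$ near the horizon. Necessarily $Zr<0$ there. The energy entering through the Dirichlet boundary is a positive multiple of $(Zr)|\partial_r\varphi|^2$, and so is nonpositive. The divergence theorem and Poincar\'e's inequality then control $\varphi$ in space-time $H^1$.

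Thus both models satisfy, on any time interval,
\begin{equation}\label{model}
\|\varphi\|_{LE_M^1}^2+\sup E[\varphi]+E[\varphi](\Sigma_R^+)\lesssim E[\varphi](0)+\|f\|^2_{LE_M^*+L^1L^2},
\end{equation}
the lateral term being absent for the first.

For $\varphi$ supported in $I_1$, the energy $E_T[\varphi]$ associated with $T$ is comparable to $E[\varphi]$. Since $T$ commutes with $W$, \eqref{box} gives
\begin{equation}\label{Tenergy}
\frac d{dt}E_T[\varphi]=-\re\int\Bigl(U\,\Box_g\varphi\,\overline{T\varphi}+(M-\mu)\,\partial_r\varphi\,\overline{[\partial_r,T]\varphi}\Bigr)r\,dr\,d\vt .
\end{equation}
Apply \eqref{model} to $\chi_hu$ and $\chi_\infty u$, and \eqref{Tenergy} to $\chi_0u$. Using Hardy's inequality, we obtain on any interval $[\tv_0,\tv_1]$
\begin{equation}\label{cond}
E[u](\tv_1)+\|u\|^2_{LE^1_M}\lesssim E[u](\tv_0)+\|(u,\partial u)\|^2_{L^2(I_2)}+\|f\|^2_{LE_M^*+L^1L^2}.
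\end{equation}

\subsection*{The resolvent}
The next arguments are of a familiar type; compare \cite{MST}. In this subsection all functions have azimuthal number $m$, and constants may depend on $m$. Let $P(\omega)=e^{i\omega\tv}\Box_ge^{-i\omega\tv}$, acting on functions on $\{r\ge r_e\}\times\Sp$. A \emph{growing mode} is a nonzero $u\in H^1$ with $P(\omega)u=0$ and $\im\omega>0$.

Let $u\in H^1$, $\im\omega>0$ and $P(\omega)u=f\in L^2$. Apply \eqref{cond} to $e^{-i\omega\tv}u$ on $(-\infty,0]$. For fixed $m$, the equation \eqref{box} is elliptic in $r>1$. So for bounded $\omega$ we obtain, with the spatial versions of the norms,
\begin{multline}\label{apriori}
(\im\omega)^{1/2}\|(\omega u,\nabla u)\|_{L^2}+\|(\omega u,\nabla u)\|_{LE_M}+\|r^{-3/2}u\|_{L^2}\\
\lesssim\|u\|_{L^2(I_1)}+\min\bigl(\|f\|_{LE_M^*},(\im\omega)^{-1/2}\|f\|_{L^2}\bigr).
\end{multline}

For large $\omega$ we return to the coordinates $(t,r,\vt)$ on $r>1$. This multiplies $u$ by a factor which equals $1$ on $I_1$ and vanishes like a positive power of $r-1$ at the horizon. Let $\beta=\sum m_ig^{t\phi_i}/g^{tt}$, a bounded real function. Pair the equation with $u$, multiply by $\bar\omega$ and take imaginary parts. There are no boundary terms, and we find
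\begin{equation}\label{large}
\im\omega\int_{r>1}\Bigl(|\nabla u|_g^2+|g^{tt}|(|\omega|^2-\beta^2)|u|^2\Bigr)\le|\omega|\int_{r>1}|fu| .
\end{equation}
Here the measure is $rU\,dr\,d\vt$, and $|\nabla u|_g$ refers to the induced metric on $\{t=0\}$. Hence the frequencies of growing modes are bounded, and there are no growing modes if $a=0$. Also, $\|u\|_{L^2(I_1)}\lesssim\|f\|_{L^2}/\im\omega$ if $|\omega|$ is large and $f$ is supported in $I_1$.

\begin{lemma}\label{limit}
Let the parameters converge on the path, and let $\omega_j\to\omega$ with $\im\omega_j>0$. Suppose that $u_j\in H^1$ is bounded in $L^2(I_1)$ and that $f_j=P_j(\omega_j)u_j\to f$ in $L^2$. If $\omega$ is real, suppose also that the $f_j$ are supported in $I_1$. Then a subsequence converges in $L^2(I_1)$ to a solution of $P(\omega)u=f$. If $\im\omega>0$, then $u\in H^1$. If $\omega$ is real, then all separated components of $u$ are outgoing.
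\end{lemma}

\begin{proof}
Everything except the last statement follows from \eqref{apriori} and Rellich's theorem. Let $\omega$ be real, and let $S$ be a joint eigenfunction of the limiting problem. The limit $u$ is $H^1$ across $r=1$, which excludes the second Frobenius solution at the horizon. If $\omega=0$, the condition $r^{-3/2}u\in L^2$ excludes the nondecaying solution at infinity.

If $\omega\ne0$, let $z_j=(r(M-\mu))^{1/2}\la u_j,S\ra$. Moving the angular derivatives onto $S$, we find for large $r$
\[
|(\partial_r^2+\omega_j^2)z_j|\lesssim r^{-2}\,r^{(n-1)/2}\|u_j(r,\cdot)\|_{L^2(\Sp)} .
\]
By \eqref{apriori}, the integral of the right side over $(r,\infty)$ is $O(1/r)$. Since $z_j\in H^1$, we may integrate the derivative of $e^{i\omega_jr}(\partial_r-i\omega_j)z_j$ from infinity. This gives $(\partial_r-i\omega_j)z_j=O(1/r)$ uniformly in $j$, and the bound passes to the limit.
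\end{proof}

Lemma \ref{limit} and Proposition \ref{modes} imply, by contradiction, that
\begin{equation}\label{low}
\|u\|_{L^2(I_1)}\lesssim\|P(\omega)u\|_{L^2}
\end{equation}
if $\omega$ is bounded, $\im\omega>0$ is small enough, and $P(\omega)u$ is supported in $I_1$. This is uniform on the path.

\begin{lemma}\label{fourier}
Suppose that there are no growing modes. Let $f$ be smooth and compactly supported in $\R\times I_1$, and let $u$ be the solution of $\Box_gu=f$ which vanishes in the past. Then $u$ is tempered in $t$ with values in $L^2(I_1)$. Its Fourier transform is a locally bounded function of $\omega\in\R$, which is the outgoing solution of the transformed equation and satisfies \eqref{low} for bounded $\omega$.
\end{lemma}

\begin{proof}
By \eqref{apriori} and Lemma \ref{limit}, $\|\varphi\|_{H^1}\lesssim_\omega\|P(\omega)\varphi\|_{L^2}$ for each $\omega$ with $\im\omega>0$. So no such $\omega$ corresponds to an approximate eigenvalue of the generator of the evolution on $H^1\times L^2$. Boundary points of the spectrum are approximate eigenvalues, and the resolvent exists for large $\im\omega$. Hence $P(\omega)^{-1}:L^2\to H^1$ is holomorphic in $\im\omega>0$.

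The function $P(\omega)^{-1}\hat f(\omega)$ thus continues the Laplace transform of $u$. By \eqref{large} and \eqref{low} we may shift the contour in the inversion formula to $\im\omega=\gamma$, and $\|e^{-\gamma t}u\|_{L^2(I_1)}=O(1/\gamma)$ as $\gamma\downarrow0$. So $u$ is tempered, and $\hat u(\cdot+i\gamma)\to\hat u$ as distributions. By Lemma \ref{limit} and the uniqueness in Proposition \ref{modes}, $\hat u(\omega+i\gamma)$ also converges pointwise and locally boundedly to the outgoing solution.
\end{proof}

\subsection*{The estimate in the absence of growing modes}
Assume that there are no growing modes with azimuthal number $m$. We prove \eqref{est} with a constant which is independent of $m$ and uniform on the path.

\emph{Sources in $I_1$.} Let $f$ and $u$ be as in Lemma \ref{fourier}. Use \eqref{modeest} for the components with $\Lambda\ge\Lambda_0$. Use \eqref{low} for the others, which involve only bounded $\omega$ and finitely many $m$. Lemma \ref{mult} removes the factor $U$ in \eqref{box}. Plancherel's theorem gives
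\begin{equation}\label{core}
\|w\Lambda u\|_{L^2(I_1)}\lesssim\|w^{-1}f\|_{L^2}.
\end{equation}
We claim that the left side of \eqref{est}, taken over all times, is $\lesssim X^2$, where
\begin{equation}\label{X}
X=\|w\Lambda u\|_{L^2(I_1)}+\|f\|_{L^2}+\min\bigl(\|w^{-1}f\|_{L^2},\|f\|_{L^1L^2}\bigr).
\end{equation}

By \eqref{cacc} and $w^{-1}\lesssim w\Lambda$, we have $\|w^{-1}(u,\partial_ru)\|_{L^2(I_2)}\lesssim X$. The commutators of $\Box_g$ with the partition of unity involve only $u$ and $\partial_ru$ on $I_2$. So \eqref{model} controls $\chi_hu$ and $\chi_\infty u$, and Lemma \ref{mult} controls the $LE_w^1$ norm of $\chi_0u$.

It remains to bound the energy of $\varphi=\chi_0u$. Integrate \eqref{Tenergy} against $\psi(t-t_0)$, where $\psi$ decreases from $1$ to $0$ on $[-1,0]$. The extra weight on $\partial_ru$ compensates for the loss on the tangential derivative. Indeed, by Lemma \ref{mult} the second term of \eqref{Tenergy} contributes at most a constant times
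\[
\|w^{-1}\partial_r\varphi\|\,\|w\psi[\partial_r,T]\varphi\|\lesssim X^2 .
\]
In the same way the first term contributes $O(X^2+X\sup_{t\le t_0}E[\varphi]^{1/2})$. This bounds an average of $E[\varphi]$ over $[t_0-1,t_0]$, and hence $E[\varphi](t_0)$ by the energy inequality on a unit interval. The claim follows.

With \eqref{core} we obtain \eqref{est} for these $f$. By density it holds for zero data and all $f\in LE_w^*$ supported in $I_1$. Here Lemma \ref{mult} allows us to choose approximations which vanish for $t<-1$.

\emph{Data in $I_2$.} Let $\Box_gu=0$, with smooth data supported in $I_2$. Let $f_*$ be a test function on $\R\times I_1$ with azimuthal number $m$. Let $u_*$ solve $\Box_gu_*=f_*$ in $r>1$ and vanish for large $t$. The isometry $(t,\phi)\mapsto(-t,-\phi)$, combined with complex conjugation, preserves $w$ and $m$. So the previous step gives $\|\partial u_*(0)\|_{L^2(I_2)}\lesssim\|w^{-1}f_*\|$. The polarized energy identity for the Killing field $\partial_t$ then yields
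\[
\Bigl|\int_{t\ge0}\partial_tu\,\bar f_*\,rU\,dt\,dr\,d\vt\Bigr|\lesssim E[u](0)^{1/2}\|w^{-1}f_*\| .
\]
By duality, $\|w1_{t\ge0}\partial_tu\|_{L^2(I_1)}\lesssim E[u](0)^{1/2}$.

Multiply $u$ by a function of $\tv$ which rises from $0$ to $1$ on a short interval $[0,\tv_0]$. The product $u_1$ is a solution as in Lemma \ref{fourier}, and its source has norm $\lesssim E[u](0)^{1/2}$ in $L^2\cap L^1L^2$. On the components with $|\omega|>c\Lambda$, the function $w\Lambda u_1$ is controlled by the bound for $w\partial_tu$ just proved. On the others $w\approx1$, so \eqref{modeest} and \eqref{low} control it by the $L^2$ norm of the source. Thus $X\lesssim E[u](0)^{1/2}$ in \eqref{X}, which gives \eqref{est} for $u$.

\emph{General data and sources.} Split the data and $f\in LE_w^*$ with the partition of unity. Solve the two model problems for the outer pieces, and cut off their solutions in $I_3\setminus I_4$. These functions are controlled by \eqref{model}. The errors from the cutoffs are bounded in $L^2$ and are supported where $w\approx1$. What remains of $u$ has data in $I_2$ and a source in $I_1$, and so is covered by the previous steps. Sources in $L^1L^2$ are handled by Duhamel's formula.

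\subsection*{The absence of growing modes}
Fix $m$, and let $\mathcal S$ be the set of $s\in[0,1]$ for which the metric with parameters $sa$ has no growing mode with azimuthal number $m$. By \eqref{large}, $0\in\mathcal S$.

The set $\mathcal S$ is open. Indeed, suppose that $s_j\to s$ and that each $s_j$ has a growing mode. The frequencies are bounded by \eqref{large}, and the modes can be normalized in $L^2(I_1)$ by \eqref{apriori}. Lemma \ref{limit} produces at $s$ either a growing mode or a nonzero outgoing solution of real frequency. Proposition \ref{modes} excludes the latter, so $s\notin\mathcal S$.

The set $\mathcal S$ is also closed. For $s\in\mathcal S$, homogeneous solutions satisfy $E[u](\tv)\lesssim E[u](0)$, uniformly in $s$. On bounded time intervals, solutions with fixed smooth data depend continuously on $s$. So the bound holds on the closure of $\mathcal S$, and it rules out growing modes.

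Hence $\mathcal S=[0,1]$, and Theorem \ref{main} is proved. \qed

\begin{thebibliography}{99}

\bibitem{AB} L. Andersson and P. Blue, \emph{Hidden symmetries and decay for the wave equation on the Kerr spacetime}, Ann. of Math. 182 (2015).

\bibitem{AAG} Y. Angelopoulos, S. Aretakis and D. Gajic, \emph{The trapping effect on degenerate horizons}, arXiv:1512.09094.

\bibitem{CPWZ} M. Cveti\v c, C. N. Pope, B. F. Whiting and H. Zhang, \emph{Mode stability for massless scalars in five-dimensional black hole backgrounds}, arXiv:2207.01653.

\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{Lectures on black holes and linear waves}, Clay Math. Proc. 17 (2013).

\bibitem{DR2} M. Dafermos and I. Rodnianski, \emph{Decay for solutions of the wave equation on Kerr exterior spacetimes I--II}, arXiv:1010.5132.

\bibitem{DRS} M. Dafermos, I. Rodnianski and Y. Shlapentokh-Rothman, \emph{Decay for solutions of the wave equation on Kerr exterior spacetimes III}, Ann. of Math. 183 (2016).

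\bibitem{FKK} V. Frolov, P. Krtou\v s and D. Kubiz\v n\'ak, \emph{Separability of Hamilton-Jacobi and Klein-Gordon equations in general Kerr-NUT-AdS spacetimes}, J. High Energy Phys. (2007).

\bibitem{GG} M. Giorgi and A. Grassi, \emph{On mode stability via Seiberg-Witten theory}, arXiv:2612.02455.

\bibitem{Ha} P. Hartman, \emph{On differential equations and the function $J_\mu^2+Y_\mu^2$}, Amer. J. Math. 83 (1961).

\bibitem{HK} L. He and S. Klainerman, \emph{A physical space derivation of Morawetz-energy estimates in Kerr spacetimes for the full subextremal case}, arXiv:2612.36763.

\bibitem{Hi} P. Hintz, \emph{Mode stability for the Klein-Gordon equation on subextremal Kerr-de Sitter spacetimes}, arXiv:2608.25868.

\bibitem{Ig} T. Igata, \emph{Stable bound orbits in six-dimensional Myers-Perry black holes}, Phys. Rev. D 92 (2015).

\bibitem{LM} P. Laul and J. Metcalfe, \emph{Localized energy estimates for wave equations on high dimensional Schwarzschild space-times}, Proc. Amer. Math. Soc. 140 (2012).

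\bibitem{LMTT} P. Laul, J. Metcalfe, S. Tikare and M. Tohaneanu, \emph{Localized energy estimates for wave equations on $(1+4)$-dimensional Myers-Perry space-times}, SIAM J. Math. Anal. 47 (2015); arXiv:1401.0465.

\bibitem{MMTT} J. Marzuola, J. Metcalfe, D. Tataru and M. Tohaneanu, \emph{Strichartz estimates on Schwarzschild black hole backgrounds}, Comm. Math. Phys. 293 (2010).

\bibitem{MS} J. Metcalfe and C. D. Sogge, \emph{Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods}, SIAM J. Math. Anal. 38 (2006).

\bibitem{MST} J. Metcalfe, J. Sterbenz and D. Tataru, \emph{Local energy decay for scalar fields on time dependent non-trapping backgrounds}, Amer. J. Math. 142 (2020).

\bibitem{MT} J. Metcalfe and D. Tataru, \emph{Global parametrices and dispersive estimates for variable coefficient wave equations}, Math. Ann. 353 (2012).

\bibitem{Mor} C. S. Morawetz, \emph{Time decay for the nonlinear Klein-Gordon equation}, Proc. Roy. Soc. London A 306 (1968).

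\bibitem{Mos} J. Moser, \emph{Various aspects of integrable Hamiltonian systems}, in Dynamical Systems, Progr. Math. 8, Birkh\"auser, 1980.

\bibitem{MP} R. C. Myers and M. J. Perry, \emph{Black holes in higher dimensional space-times}, Ann. Physics 172 (1986).

\bibitem{Ol} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.

\bibitem{Pe} P.-B. Peters, \emph{Price's law for scalar waves on $1+4$ dimensional subextremal Myers-Perry spacetimes}, arXiv:2610.33812.

\bibitem{PS} G. P\'olya and G. Szeg\H o, \emph{Problems and Theorems in Analysis II}, Springer, 1976.

\bibitem{Sb} J. Sbierski, \emph{Characterisation of the energy of Gaussian beams on Lorentzian manifolds: with applications to black hole spacetimes}, Anal. PDE 8 (2015).

\bibitem{Sc} V. Schlue, \emph{Decay of linear waves on higher-dimensional Schwarzschild black holes}, Anal. PDE 6 (2013).

\bibitem{SR} Y. Shlapentokh-Rothman, \emph{Quantitative mode stability for the wave equation on the Kerr spacetime}, Ann. Henri Poincar\'e 16 (2015).

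\bibitem{TT} D. Tataru and M. Tohaneanu, \emph{A local energy estimate on Kerr black hole backgrounds}, Int. Math. Res. Not. (2011).

\bibitem{To} M. Tohaneanu, \emph{Strichartz estimates on Kerr black hole backgrounds}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{Wh} B. F. Whiting, \emph{Mode stability of the Kerr black hole}, J. Math. Phys. 30 (1989).

\end{thebibliography}

\end{document}
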